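\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\co}{\mathrm{co}}
\newcommand{\s}{\sigma}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Roman{main}}
\newtheorem*{question}{Question}

\begin{document}

\title[The Spaces $X^{**}/X$]{Shrinking Norms and the Spaces of the Form $X^{**}/X$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
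We show that there are Banach spaces which are not isomorphic to $X^{**}/X$ for any Banach space $X$. More precisely, the Johnson--Lindenstrauss space built on a set $A$ of branches of the dyadic tree has this form if and only if $A$ is a Borel set. In the positive direction, an explicit shrinking norm shows that every Plichko space has this form. This extends the theorems of Lindenstrauss and of Davis, Figiel, Johnson and Pe\l{}czy\'nski. For spaces with Corson's property (C), we determine which subspaces of $\ell_\infty$, and which spaces of density less than the continuum, have this form. Finally, every infinite-dimensional $X^{**}/X$ has an infinite-dimensional separable quotient, and every non-separable one has an uncountable biorthogonal system.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The quasi-reflexive space of R. C. James \cite{J1} showed that the quotient $X^{**}/X$ can be one-dimensional, and it is natural to ask what else this quotient can be. Let us call a Banach space a \emph{residuum} if it is isomorphic to $X^{**}/X$ for some Banach space $X$. Building on a later construction of James \cite{J2}, J. Lindenstrauss \cite{Li} proved in 1971 that every separable space is a residuum. In 1974, W. J. Davis, T. Figiel, W. B. Johnson and A. Pe\l{}czy\'nski \cite{DFJP} extended this to all weakly compactly generated (WCG) spaces, and S. F. Bellenot \cite{Be} later developed the method of $J$-sums. Separable spaces can also have non-separable residua. Lindenstrauss and C. Stegall \cite{LS} obtained $\ell_2(2^\N)$ from the predual $JT_*$ of the James Tree space \cite{J3}, and E. Odell obtained $\ell_1(2^\N)$ (see \cite[Remark 1.7]{AD}). Recently S. A. Argyros and P. Motakis \cite{AM} obtained $c_0(2^\N)$ from a space $X_\alpha$ with a shrinking basis and an explicit norm. As far as we know, it has remained open whether every Banach space is a residuum.

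In this paper we give a negative answer, with no additional set-theoretic assumptions, and we describe the residua in several classes of spaces. The counterexample lives on the dyadic tree $T$, whose branches we identify with the points of $2^\N$. For $A\subset 2^\N$ consider the space of Johnson--Lindenstrauss type \cite{JL}
\[
JL_A=\overline{\spn}\big(c_0(T)\cup\{1_\s:\s\in A\}\big)\subset\ell_\infty(T).
\]

\begin{main}\label{TI}
The space $JL_A$ is isomorphic to $X^{**}/X$ for some Banach space $X$ if and only if $A$ is a Borel subset of $2^\N$.
\end{main}

No separability or definability is assumed of $X$ or of the isomorphism. The main point of the proof is that both are automatic.

All our positive results come from one norm, which we now describe. The norm of $X_\alpha$ in \cite{AM} is an $\ell_2$ sum over very fast growing families of averages, a device that goes back to Odell and Th. Schlumprecht \cite{OS95,OS00}. We keep only one feature of these averages: they lie in the unit ball of $\ell_1$ and are uniformly small on the segments of the tree. We then replace the segments by an arbitrary compact convex set.

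Let $\cR=(R_n)_n$ be a sequence of reflexive spaces, and let $K$ be a convex, symmetric, weak* compact subset of their $\ell_\infty$ sum $\ell_\infty(\cR)$. We set
\[
\|x\|_K=\sup\Big(\sum_{i=1}^d f_i(x)^2\Big)^{1/2}.
\]
Here $f_1<\dots<f_d$ are successive functionals with $\|f_i\|_1\le1$ such that, for $i>1$, the functional $f_i$ is bounded by $2^{-\max\supp f_{i-1}}$ on all restrictions of elements of $K$ to intervals. The space $X_K$ is the completion of the finitely supported sequences.

\begin{main}\label{TII}
The quotient $X_K^{**}/X_K$ is isometric to the closed subspace $Z_K$ of $\ell_\infty(\cR)/c_0(\cR)$ generated by $K$.
\end{main}

Recall that a space is \emph{Plichko} if it has a linearly dense subset such that the functionals with countable support on it form a norming subspace. It is \emph{weakly Lindel\"of determined} (WLD) if the subset can be chosen so that all functionals have countable support. Every WCG space is WLD. The spaces $L_1(\mu)$, $C[0,\omega_1]$ and $C([0,1]^\Gamma)$ are Plichko; see \cite{Ka,HMVZ}.

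\begin{main}\label{TIII}
Every Plichko space is a residuum. More precisely, $Z$ is Plichko if and only if it is isomorphic to $X^{**}/X$ for a space $X$ whose dual is WCG and Asplund.
\end{main}

For spaces with Corson's property (C), these constructions account for all residua in two cases.

\begin{main}\label{TIV}
Let $Z$ be a Banach space with property (C).
\begin{enumerate}
\item If $Z$ embeds into $\ell_\infty$, the following are equivalent.
\begin{enumerate}
\item $Z$ is a residuum.
\item $Z$ is isomorphic to the subspace of $\ell_\infty/c_0$ generated by a convex, symmetric, weak* compact subset of $\ell_\infty$.
\item $Z$ is isomorphic to $X^{**}/X$, where $X$ has a shrinking basis and $X^*$ does not contain $\ell_1$.
\end{enumerate}
\item If the density of $Z$ is less than $\mathfrak c$, then $Z$ is a residuum if and only if it is WLD.
\end{enumerate}
\end{main}

Thus the residua in (1) all come from spaces of the same kind as $JT_*$ and $X_\alpha$. Part (2) concerns non-separable spaces only when the continuum hypothesis fails. Part (1) rests on Theorem \ref{rigidity}, whose closest predecessor is the theorem of M. Valdivia \cite{Va} that $X$ is the direct sum of a reflexive and a separable space whenever $X^{**}/X$ is separable.

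Our last result holds for all residua.

\begin{main}\label{TV}
Let $X$ be a Banach space.
\begin{enumerate}
\item If $X^{**}/X$ is infinite-dimensional, it has an infinite-dimensional separable quotient.
\item If $X^{**}/X$ is non-separable, it has an uncountable biorthogonal system.
\end{enumerate}
\end{main}

For dual spaces, the first property is due to Argyros, P. Dodos and V. Kanellopoulos \cite{ADK}, and the second comes from the work of Stegall \cite{St}. We use results from both papers. For spaces without these properties, see \cite{Ar} for the first and \cite[Chapter 4]{HMVZ} for the second.

Theorem \ref{TII} is proved in Section 3, Theorem \ref{TIII} in Sections 4 and 5, Theorems \ref{TIV} and \ref{TV} in Section 5, and Theorem \ref{TI} in Section 6. We do not obtain a description of all residua. All spaces are real, and unexplained terminology can be found in \cite{FHHMZ,LT}.

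\section{Discussion on the Classical Constructions}

We first collect the elementary properties of the quotient $X^{**}/X$. We then explain where two natural approaches to the problem stop, and list the known results on which we rely.

\subsection{The quotient $X^{**}/X$}
We write $X^{\co}=X^{**}/X$ and denote by $Q:X^{**}\to X^{\co}$ the quotient map. The dual of $X^{\co}$ is the subspace $X^\perp$ of $X^{***}$. Every $\xi\in X^{***}$ is the sum of $\xi|_X\in X^*$ and $\xi-\xi|_X\in X^\perp$. Hence
\begin{equation}\label{duality}
X^{***}=X^*\oplus X^\perp,\qquad (X^*)^{\co}\simeq (X^{\co})^*.
\end{equation}
For a closed subspace $Y$ of $X$, we identify $Y^{**}$ with $Y^{\perp\perp}$.

\begin{lemma}\label{exact}
Let $Y$ be a closed subspace of $X$.
\begin{enumerate}
\item[(i)] $Y^{\co}$ is canonically isomorphic to the closed subspace $Q(Y^{\perp\perp})$ of $X^{\co}$. With this identification, $(X/Y)^{\co}\simeq X^{\co}/Y^{\co}$.
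\item[(ii)] If $Y$ is separable and $Y_1^{\co}=Y^{\co}$ for every separable closed subspace $Y_1\supset Y$ of $X$, then $X^{\co}=Y^{\co}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $w\in Y^{\perp\perp}$ and $x\in X$ we have
\[
\dist(x,Y)=\dist(x,Y^{\perp\perp})\le\|x-w\|.
\]
Hence $\dist(w,Y)\le 2\dist(w,X)$, which gives the first assertion. Since $(X/Y)^{**}=X^{**}/Y^{\perp\perp}$, both spaces in the second assertion are $X^{**}/(X+Y^{\perp\perp})$.

Under the assumption of (ii), part (i) shows that every separable closed subspace of $X/Y$ is reflexive. Thus $X/Y$ is reflexive, and we apply (i) again.
\end{proof}

\subsection{Two natural approaches}
The first approach is to extend the construction of \cite{DFJP,Be}. It starts from reflexive spaces $R_n$ and contractions $R_n\to R_{n+1}$, and uses these maps to define the square variation of a sequence. The resulting residuum is the direct limit of the $R_n$. Such a limit is generated by countably many weakly compact sets, so it is always WCG. In our construction there are no maps between the $R_n$. The set $K$ specifies which sequences are to be regarded as constant.

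The second approach is to look for a property of residua that passes to subspaces or to quotients. However, $c_0(\Gamma)$ is WCG, so \eqref{duality} shows that $\ell_1(\Gamma)$ and $\ell_\infty(\Gamma)$ are residua for every set $\Gamma$. Every Banach space is therefore both a quotient and a subspace of a residuum, and no such property can give a counterexample.

\subsection{Known results}
A space is \emph{Asplund} if its separable subspaces have separable duals. We shall use the following facts; see \cite{FHHMZ,HMVZ}.
\begin{enumerate}
\item[(A1)] If $X$ is Asplund, then $B_{X^*}$ is weak* sequentially compact.
\item[(A2)] If $X^*$ is WCG, then $X$ is Asplund. Moreover, $B_{X^{**}}$ is an Eberlein compact, so every element of $X^{**}$ is the weak* limit of a sequence in $X$.
\item[(A3)] A WCG Asplund space $E$ has a biorthogonal system $(u_i,w_i)_i$ with $\{u_i\}_i$ linearly dense in $E$ and $\{w_i\}_i$ linearly dense in $E^*$ \cite{Fa}.
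\item[(A4)] If $Y$ is separable and $Y^*$ is not, then $Y^*$ has a biorthogonal system of cardinality $\mathfrak c$ \cite{St}.
\item[(A5)] If $V$ is separable and does not contain $\ell_1$, then every element of $B_{V^{**}}$ is the weak* limit of a sequence in $B_V$ \cite{OR}.
\end{enumerate}

\begin{remark}\label{biasplund}
If every separable subspace of $X$ has a separable bidual, then $X$ and $X^*$ are Asplund. Indeed, a separable subspace of $X^*$ is normed by a separable subspace $Y$ of $X$, and so it embeds into $Y^*$.
\end{remark}

A space has \emph{property (C)} if every family of closed convex sets with empty intersection has a countable subfamily with empty intersection. This property passes to closed subspaces and to quotients. All WLD spaces have it, and $\ell_\infty$ does not. R. Pol \cite{P1} proved the following.
\begin{enumerate}
\item[(C1)] If a closed subspace $Y$ of $E$ and the quotient $E/Y$ have property (C), then so does $E$.
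\item[(C2)] If $E$ has property (C) and $M\subset E^*$ is bounded and convex, then each point in the weak* closure of $M$ is in the weak* closure of a countable subset of $M$.
\end{enumerate}
We call a subset of a dual space \emph{countably closed} if it contains the weak* closure of each of its countable subsets. In the situation of (C2), a countably closed $M$ is weak* closed.

\section{The Shrinking Norm of a Compact Set}

In this section we define the admissible families and the space $X_K$.

\subsection{The compact set}
Fix a sequence $\cR=(R_n)_{n\ge1}$ of reflexive spaces. We denote by $\ell_\infty(\cR)$, $c_0(\cR)$ and $c_{00}(\cR)$ the spaces of bounded, norm null and finitely supported sequences $x=(x(n))_n$ with $x(n)\in R_n$. The space $\ell_\infty(\cR)$ is the dual of $\ell_1(\cR^*)$, where $\cR^*=(R_n^*)_n$. On bounded sets, its weak* topology is that of coordinatewise weak convergence. The quotient map $\pi:\ell_\infty(\cR)\to\ell_\infty(\cR)/c_0(\cR)$ satisfies
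\[
\|\pi x\|=\limsup_n\|x(n)\|.
\]
For an interval $I$ of $\N$, possibly empty or infinite, $P_I$ is the restriction to $I$. The meaning of $P_{\le n}$ and $P_{>n}$ is the obvious one. The smallest interval containing $\supp x$ is $\ran x$, and $x<y$ means $\max\supp x<\min\supp y$.

We also fix a non-empty, convex, symmetric, weak* compact set $K\subset\ell_\infty(\cR)$, and put
\[
Z_K=\overline{\spn}\,\pi(K).
\]

\subsection{Admissible Families}
For $f\in\ell_1(\cR^*)$ let
\[
|f|_K=\sup\{|f(P_Iy)|: y\in K,\ I\text{ an interval of }\N\}.
\]
Since $K$ is bounded, this is a continuous seminorm.

\begin{definition}
A family $f_1<\dots<f_d$ of non-zero elements of $c_{00}(\cR^*)$ is \textbf{admissible} if $\|f_i\|_1\le1$ for all $i$ and
\[
|f_i|_K\le 2^{-\max\supp f_{i-1}}\qquad\text{for }1<i\le d.
\]
\end{definition}

\begin{remark}\label{restrict}
\begin{enumerate}
\item A subfamily of an admissible family is admissible. So is the family obtained by restricting all terms to an interval and deleting those that vanish.
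\item Let $R_n=\R$, enumerate $T$ level by level, and let $K$ be the weak* closed absolutely convex hull of the indicators of the branches. An average $\alpha^*$ of size $s$ in the sense of \cite{AM} satisfies $|\alpha^*|_K\le 1/s$. Hence the very fast growing families of \cite{AM} are admissible.
\end{enumerate}
\end{remark}

\subsection{Definition of the Norm}
For $x\in\prod_nR_n$ we set
\[
\|x\|_K=\sup\Big\{\Big(\sum_{i=1}^d f_i(x)^2\Big)^{1/2}:(f_i)_{i=1}^d\text{ admissible}\Big\}\in[0,\infty].
\]
Families with one term give $\|x\|_\infty\le\|x\|_K$, and equality holds if $x$ has only one non-zero coordinate. Thus $\|\cdot\|_K$ is a norm on $c_{00}(\cR)$, and $X_K$ denotes the completion. By Remark \ref{restrict}(1),
\begin{equation}\label{bimonotone}
\|P_Ix\|_K\le\|x\|_K=\lim_n\|P_{\le n}x\|_K
\end{equation}
for every interval $I$. In particular, $(R_n)_n$ is a bimonotone Schauder decomposition of $X_K$.

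\section{Properties of $X_K$}

Here we prove Theorem \ref{TII}. We identify $X_K^{**}$ with a space of sequences, compute the quotient norm, and then use a separation argument to find the range of $\pi$.

\subsection{Upper $\ell_2$ estimates}

\begin{proposition}
If $x_1<\dots<x_m$ are in $c_{00}(\cR)$, then
\[
\Big\|\sum_{k=1}^m x_k\Big\|_K^2\le 3\sum_{k=1}^m\|x_k\|_K^2.
\]
\end{proposition}

\begin{proof}
Let $x=\sum_kx_k$ and let $(f_i)_i$ be admissible. Set
\[
M_i=\{k:\ran x_k\cap\ran f_i\ne\emptyset\}.
\]
If $\#M_i\le1$, then $f_i(x)^2=\sum_kf_i(x_k)^2$. These indices together contribute at most $\sum_k\|x_k\|_K^2$.

If $\#M_i\ge2$, we use $\|f_i\|_1\le1$ to get $f_i(x)^2\le\sum_{k\in M_i}\|x_k\|_\infty^2$. In this case $\ran f_i$ contains an endpoint of $\ran x_k$ for every $k\in M_i$. Hence each $k$ belongs to at most two such sets $M_i$, and these indices contribute at most $2\sum_k\|x_k\|_K^2$.
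\end{proof}

\begin{corollary}\label{bidual}
The decomposition $(R_n)_n$ is shrinking, and $X_K^{**}$ is canonically isometric to $\{x\in\ell_\infty(\cR):\|x\|_K<\infty\}$ with the norm $\|\cdot\|_K$.
\end{corollary}

\begin{proof}
By the proposition, bounded block sequences are weakly null, so the decomposition is shrinking. Let $w\in X_K^{**}$. Since the $R_n$ are reflexive, the vectors $P_{\le n}^{**}w$ are the partial sums of a sequence $x\in\prod_nR_n$. They converge weak* to $w$ and have norm at most $\|w\|$. Thus $x$ determines $w$, and $\|x\|_K=\|w\|$. Conversely, if $\|x\|_K<\infty$, then any weak* cluster point of $(P_{\le n}x)_n$ corresponds to $x$.
\end{proof}

\subsection{The quotient norm}

\begin{lemma}\label{quotientnorm}
For every $x\in X_K^{**}$ we have $\dist(x,X_K)=\|\pi x\|$.
\end{lemma}

\begin{proof}
By \eqref{bimonotone} and the density of $c_{00}(\cR)$ in $X_K$,
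\[
\dist(x,X_K)=\lim_n\|P_{>n}x\|_K\ge\|\pi x\|.
\]
Let $(f_i)_{i=1}^d$ and $(g_j)_{j=1}^e$ be admissible families supported in $[1,n]$ and $(n,\infty)$ respectively. If $e\ge2$, then $|g_2|_K\le2^{-n}$. Hence the family $f_1,\dots,f_d,g_2,\dots,g_e$ is admissible. As $|g_1(x)|\le\|P_{>n}x\|_\infty$, taking suprema gives
\[
\|P_{\le n}x\|_K^2+\|P_{>n}x\|_K^2\le\|x\|_K^2+\|P_{>n}x\|_\infty^2.
\]
Letting $n\to\infty$ we obtain $\dist(x,X_K)\le\|\pi x\|$.
\end{proof}

\begin{lemma}\label{Kbounded}
The set $K$ is a bounded subset of $X_K^{**}$.
\end{lemma}

\begin{proof}
If $(f_i)_i$ is admissible and $y\in K$, then $|f_i(y)|\le2^{-(i-1)}$ for $i>1$. Hence $\|y\|_K^2\le\|y\|_\infty^2+1/3$.
\end{proof}

\subsection{The range of $\pi$}

\begin{lemma}\label{hull}
There is a convex weak* compact set $L\subset\ell_\infty(\cR)$ which contains $P_I(K)$ for every interval $I$ and satisfies $\pi(L)\subset Z_K$.
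\end{lemma}

\begin{proof}
The set $\mathcal I$ of all intervals is a countable compact subset of $\{0,1\}^\N$. The map $(I,y)\mapsto P_Iy$ is weak* continuous on $\mathcal I\times K$. Let $L$ be the set of its weak* integrals with respect to all Radon probability measures. Then $L$ is convex and weak* compact, and it contains every $P_I(K)$.

Decompose a measure over the countably many sets $\{I\}\times K$. Since $K$ is convex and compact, the integral has the form $\sum_I\lambda_IP_Iy_I$, with $y_I\in K$, $\lambda_I\ge0$ and $\sum_I\lambda_I=1$. This series converges in $\|\cdot\|_\infty$, and each $\pi(P_Iy_I)$ is either $0$ or $\pi y_I$.
\end{proof}

\begin{lemma}\label{range}
If $x\in\ell_\infty(\cR)$ and $\pi x\notin Z_K$, then $\|x\|_K=\infty$.
\end{lemma}

\begin{proof}
Choose $0<\delta<\dist(\pi x,Z_K)$. Given $n\in\N$, put $t=2^n\|x\|_\infty$ and
\[
C=tL+\delta B_{\ell_\infty(\cR)}+P_{\le n}\big(\ell_\infty(\cR)\big).
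\]
This convex set is the sum of a weak* compact set and a weak* closed subspace, so it is weak* closed. By Lemma \ref{hull}, $x\notin C$. Hence there is $f\in\ell_1(\cR^*)$ with $\|f\|_1=1$ and $f(x)>\sup_Cf$. The first $n$ coordinates of $f$ must vanish, and
\[
f(x)>t|f|_K+\delta.
\]
This inequality also holds for $g=P_{\le m}f$ if $m$ is large. Since $g(x)\le\|x\|_\infty$, we have found a finitely supported $g$ with
\[
\min\supp g>n,\qquad\|g\|_1\le1,\qquad|g|_K<2^{-n},\qquad g(x)>\delta.
\]
We repeat this choice, each time taking for $n$ the maximum of the support of the previous functional. For every $d$ we get an admissible family of length $d$ which shows that $\|x\|_K\ge\delta\sqrt d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TII}]
By Lemma \ref{quotientnorm}, $\pi$ induces an isometry of $X_K^{**}/X_K$ onto a closed subspace of $\ell_\infty(\cR)/c_0(\cR)$. This subspace contains $Z_K$ by Lemma \ref{Kbounded}, and it is contained in $Z_K$ by Lemma \ref{range}.
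\end{proof}

\section{The Non-separable Variant and Plichko Spaces}

We now take for each $R_n$ a renorming of $\ell_2(\Gamma)$ and prove the direct implication of Theorem \ref{TIII}. The task is to write the norm of a Plichko space as a pointwise limit of norms equivalent to a Hilbert norm.

Let $Z$ be a Plichko space, witnessed by a linearly dense family $(z_\gamma)_{\gamma\in\Gamma}$. The support of $\phi\in Z^*$ is $\{\gamma:\phi(z_\gamma)\ne0\}$. After passing to an equivalent norm and scaling, we may assume that $\|z_\gamma\|\le1$ for all $\gamma$ and that
\begin{equation}\label{norming}
\|z\|=\sup\{\phi(z):\phi\in B_{Z^*}\text{ has countable support}\}\qquad(z\in Z).
\end{equation}
Define $U:\ell_1(\Gamma)\to Z$ by $Ua=\sum_\gamma a(\gamma)z_\gamma$.

\subsection{Averages of finite sets}
For each finite $H\subset\Gamma$, use \eqref{norming} to choose countably many countably supported functionals in $B_{Z^*}$ which compute the norm on $\spn\{z_\gamma:\gamma\in H\}$. Let $c(H)$ be the union of their supports. If $a$ has finite support $G$, then
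\begin{equation}\label{closedset}
H\subset G\ \text{ and }\ c(H)\cap G\subset H\quad\Longrightarrow\quad\|U(1_Ha)\|\le\|Ua\|.
\end{equation}
Indeed, each functional chosen for $H$ takes the same value at $U(1_Ha)$ and at $Ua$.

Write the countable set $c(H)$ as an increasing union of sets $c_n(H)$ with $\#c_n(H)\le n$. For finite $F\subset\Gamma$ put
\[
\Phi_n(F)=F\cup\bigcup_{H\subset F}c_n(H),\qquad
\chi_{F,n}=\frac1n\sum_{j=0}^{n-1}1_{\Phi_n^j(F)},
\]
where $\Phi_n^j$ is the $j$-th iterate. For $a\in\ell_2(\Gamma)$ define
\[
p_n(a)=\max\Big\{\frac1n\|a\|_2,\ \sup_{\#F\le n}\|U(\chi_{F,n}\,a)\|\Big\}.
\]
For $\#F\le n$, the cardinality of $\supp\chi_{F,n}$ is bounded by a number depending only on $n$. Hence $p_n$ is an equivalent norm on $\ell_2(\Gamma)$. Also, $p_n(a)\le\|a\|_1$.

\begin{lemma}\label{limitnorm}
For every $a\in\ell_1(\Gamma)$ we have $\lim_np_n(a)=\|Ua\|$.
\end{lemma}

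\begin{proof}
Since $p_n\le\|\cdot\|_1$ and $\|U\|\le1$, we may assume that $a$ has finite support $G$. Let $n\ge\#G$ be so large that $c_n(H)\cap G=c(H)\cap G$ for all $H\subset G$. The choice $F=G$ gives $p_n(a)\ge\|Ua\|$.

Now let $F$ be any finite set and put $H_j=G\cap\Phi_n^j(F)$. These sets increase with $j$, and $c(H_j)\cap G\subset H_{j+1}$. There are at most $\#G$ indices $j$ with $H_{j+1}\ne H_j$. For every other $j$, \eqref{closedset} gives $\|U(1_{H_j}a)\|\le\|Ua\|$. Therefore
\[
\|U(\chi_{F,n}\,a)\|\le\frac1n\sum_{j=0}^{n-1}\|U(1_{H_j}a)\|\le\|Ua\|+\frac{\#G}{n}\|a\|_1.
\]
This bound does not depend on $F$, and the lemma follows.
\end{proof}

\subsection{The representation}

\begin{theorem}\label{plichko}
There is a space $X$ such that $X^{**}/X$ is isometric to $Z$ with the norm \eqref{norming}, both $X$ and $X^*$ are WCG, and $X^*$ is Asplund.
\end{theorem}

\begin{proof}
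Let $R_n=(\ell_2(\Gamma),p_n)$ and $\Delta a=(a,a,\dots)$. The ball $B_{\ell_1(\Gamma)}$ is weakly compact in $\ell_2(\Gamma)$. Hence $K=\Delta(B_{\ell_1(\Gamma)})$ is a convex, symmetric, weak* compact subset of the unit ball of $\ell_\infty(\cR)$. By Lemma \ref{limitnorm}, $Ua\mapsto\pi\Delta a$ is a well-defined isometry between dense subspaces of $Z$ and $Z_K$. So the first assertion holds for $X=X_K$, by Theorem \ref{TII}.

The spaces $X$ and $X^*$ are generated by the reflexive subspaces $R_n$ and $R_n^*$ respectively, so they are WCG.

By Theorem \ref{TII}, $X^{**}$ is the closed span of $X\cup K$. By Lemma \ref{Kbounded}, $\Delta:\ell_1(\Gamma)\to X^{**}$ is bounded. Hence the vectors
\[
\Delta e_\gamma,\quad P_{\{n\}}\Delta e_\gamma\qquad(\gamma\in\Gamma,\ n\in\N)
\]
are linearly dense in $X^{**}$. Each element of $c_{00}(\cR^*)$, and thus each element of $X^*$, vanishes on all but countably many of them. If $V\subset X^*$ is separable, only countably many of these vectors have a non-zero restriction to $V$. These restrictions are linearly dense in $V^*$, so $V^*$ is separable.
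\end{proof}

\section{Properties of $X^{**}/X$}

In this section $X$ is an arbitrary Banach space and $Z=X^{\co}$. We study the parts of $Z$ and $Z^*$ that come from separable subspaces of $X$ and $X^*$. This completes the proof of Theorem \ref{TIII} and gives Theorems \ref{TIV} and \ref{TV}.

\subsection{The separably generated parts}
Letting $Y$ and $V$ range over the separable closed subspaces of $X$ and $X^*$ respectively, we set
\[
Z_0=\bigcup_YY^{\co}\subset Z,\qquad D=\bigcup_V\big(X^\perp\cap V^{\perp\perp}\big)\subset Z^*.
\]
In both unions, any countably many members are contained in a single one. Hence $Z_0$ is a closed linear subspace and $D$ is a countably closed linear subspace. We write $B_D=D\cap B_{Z^*}$.

\begin{lemma}\label{parts}
\begin{enumerate}
\item[(i)] If $V\subset X^*$ is separable and $\xi\in V^{\perp\perp}$, then $\xi-\xi|_X\in D$.
\item[(ii)] $Z_0$ separates the points of $D$.
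\item[(iii)] If $X$ is Asplund, then $\|z\|\le2\sup\{\phi(z):\phi\in B_D\}$ for every $z\in Z_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), enlarge $V$ by the vector $\xi|_X$.

For (ii), let $\phi\in X^\perp\cap V^{\perp\perp}$ and $w\in X^{**}$ satisfy $\phi(w)\ne0$. Choose a separable $Y\subset X$ such that the restriction map $V\to Y^*$ is an isometry. By the Hahn--Banach theorem, some $w'\in Y^{\perp\perp}$ agrees with $w$ on $V$. Then $Qw'\in Z_0$ and $\phi(w')=\phi(w)\ne0$.

For (iii), write $z=Qw$ with $w\in Y^{\perp\perp}$ and $Y$ separable. Choose $\psi\in B_{X^\perp}$ with $\psi(w)=\|z\|$. By Goldstine's theorem there are $u_n\in B_{X^*}$ such that $u_n\to0$ pointwise on $Y$ and $w(u_n)\to\|z\|$. By (A1) we may assume that $(u_n)_n$ converges weak* to some $u\in B_{X^*}$. Then $u\in Y^\perp$, so $w(u)=0$. Any weak* cluster point $\phi\in X^{***}$ of the sequence $(u_n-u)/2$ belongs to $B_D$ and satisfies $\phi(w)=\|z\|/2$.
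\end{proof}

\begin{proof}[Proof of Theorem \ref{TIII}]
One implication is Theorem \ref{plichko}. For the other, let $X^*$ be WCG and Asplund. By (A2), $X$ is Asplund and $Z=Z_0$. So $D$ is norming for $Z$, by Lemma \ref{parts}(iii).

Let $(u_i,w_i)_i$ be the system given by (A3) for $E=X^*$. The vectors $Qw_i$ are linearly dense in $Z$. A separable $V\subset X^*$ lies in the closed span of countably many $u_i$, so all but countably many $w_i$ belong to $V^\perp$. Thus every element of $D$ has countable support on $(Qw_i)_i$.
\end{proof}

\subsection{Separable quotients and biorthogonal systems}
We need two further known results. If $V$ is separable and $V^*$ is not, then $V^{**}$ contains an uncountable unconditional basic family. This is proved in \cite{ADK} when $V$ does not contain $\ell_1$, and otherwise $V^{**}$ contains $\ell_1(\mathfrak c)$. Also, a space whose dual contains an unconditional basic sequence has an infinite-dimensional separable quotient \cite{HJ}; see also \cite{ADK}.

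\begin{proof}[Proof of Theorem \ref{TV}(1)]
\textbf{Case 1: $X^*$ is not Asplund.} Let $V\subset X^*$ be a separable closed subspace with non-separable dual. Let $E\subset V^{**}$ be the closed span of an uncountable unconditional family with constant $C$. There is a countable subfamily whose closed span $E_0$ satisfies $\dist(v,E_0)=\dist(v,E)$ for all $v\in V$. If $\xi$ is in the span of the remaining vectors and $v\in V$, then
\[
C^{-1}\|\xi\|\le\dist(\xi,E_0)\le\|\xi-v\|+\dist(v,E)\le2\|\xi-v\|.
\]
Hence $V^{\co}$ contains an unconditional basic sequence. By Lemma \ref{exact} and \eqref{duality}, so does $Z^*$.

\textbf{Case 2: $X^*$ is Asplund.} There is a separable $V\subset X^*$ with $\dim V^{\co}=\infty$. Otherwise these dimensions would be bounded, and Lemma \ref{exact}(ii), applied to a $V$ for which the maximum is attained, would make $(X^*)^{\co}\simeq Z^*$ finite-dimensional.

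By Lemma \ref{parts}(i), $D$ therefore contains a linearly independent sequence $(\phi_n)_n$. It lies in $V_1^{\perp\perp}$ for some separable $V_1\subset X^*$. The subspace $N=\bigcap_n\ker\phi_n$ of $X^{**}$ contains both $X$ and $V_1^\perp$. So $X^{**}/N$ is an infinite-dimensional quotient both of $Z$ and of the separable space $V_1^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TV}(2)]
\textbf{Case 1: some separable $Y\subset X$ has a non-separable bidual.} Apply (A4) to $Y^*$ if it is separable. Otherwise apply it to $Y$ and interchange the vectors and the functionals. We get an uncountable biorthogonal system $(w_\alpha,\phi_\alpha)_\alpha$ in $Y^{**}\times Y^{***}$, and we may assume that $(\phi_\alpha)_\alpha$ is bounded.

The restrictions $\phi_\alpha|_Y$ lie in a weak* compact metrizable set. Thus, for all but countably many $\alpha$, there are distinct indices $\beta_n$ with $\phi_{\beta_n}|_Y\to\phi_\alpha|_Y$ weak*. Let $\psi_\alpha\in Y^{***}$ be a weak* cluster point of $(\phi_{\beta_n})_n$. It vanishes on every $w_\gamma$, and $\phi_\alpha-\psi_\alpha$ vanishes on $Y$. These differences and the classes of the $w_\alpha$ form an uncountable biorthogonal system in $Y^{\co}$. The functionals extend to $Z$.

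\textbf{Case 2: every separable subspace of $X$ has a separable bidual.} By Remark \ref{biasplund}, $X$ and $X^*$ are Asplund.

We claim that no countable subset of $Z$ separates the points of $D$. Otherwise $(B_D,w^*)$ admits a continuous injection into $\R^\N$. Closed subsets of $B_D$ are countably compact, so they have compact images. The injection is then a homeomorphism onto a compact metric space. By Lemma \ref{parts}(iii), $Z_0$ embeds into $C(B_D)$ and is separable. Thus $Z_0=Y^{\co}$ for one separable $Y$, and Lemma \ref{exact}(ii) gives $Z=Z_0$. This contradicts the non-separability of $Z$.

Suppose that $\alpha<\omega_1$ and that a biorthogonal system $(w_\beta,\phi_\beta)_{\beta<\alpha}$ in $X^{**}\times D$ has been chosen. Take a separable $V\subset X^*$ with all $\phi_\beta$ in $V^{\perp\perp}$. Since $X^{**}/V^\perp=V^*$ is separable, there is a countable set $M\subset X^{**}$ which contains the $w_\beta$ and for which $M+V^\perp$ is dense. By the claim, some non-zero $\phi_\alpha\in D$ vanishes on $M$. It cannot vanish on $V^\perp$, so there is $w_\alpha\in V^\perp$ with $\phi_\alpha(w_\alpha)=1$. This extends the system, and $(Qw_\alpha,\phi_\alpha)_{\alpha<\omega_1}$ is as required.
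\end{proof}

\subsection{Automatic separability}
Let $Z_1=D_\perp$ be the set of all $z\in Z$ on which every element of $D$ vanishes.

\begin{lemma}\label{split}
If $X$ is Asplund and $Z$ has property (C), then $D$ is weak* closed and $Z=Z_0\oplus Z_1$.
\end{lemma}

\begin{proof}
By (C2), $B_D$ is weak* closed. By the Krein--\v Smulian theorem, so is $D$. Hence $(Z/Z_1)^*=D$. The quotient map $Z\to Z/Z_1$ is bounded below on $Z_0$ by Lemma \ref{parts}(iii), and the image of $Z_0$ is dense by Lemma \ref{parts}(ii). So it maps $Z_0$ isomorphically onto $Z/Z_1$.
\end{proof}

\begin{theorem}\label{rigidity}
Suppose that $Z=X^{**}/X$ has property (C) and that a sequence of functionals separates its points. Then $X$ has a reflexive subspace $R$ such that, for $S=X/R$, the dual $S^*$ is separable and does not contain $\ell_1$. Moreover, $S^{**}/S$ is isomorphic to $Z$.
\end{theorem}

\begin{proof}
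\textbf{Step 1: $X$ is Asplund.} Let $Y\subset X$ be a separable closed subspace. Since $Y^{\co}$ embeds into $Z$, there are $\phi_n\in Y^{***}$ with $\bigcap_n\ker\phi_n=Y$. For the same reason, (C1) shows that $Y^{**}$ has property (C). By Goldstine's theorem and (C2), there is a separable closed subspace $V\subset Y^*$ with $\phi_n\in V^{\perp\perp}$ for all $n$. We enlarge $V$ so that it separates the points of $Y$.

If $w\in Y^{**}$ vanishes on $V$, then $\phi_n(w)=0$ for all $n$. So $w\in Y$, and hence $w=0$. Therefore $Y^*=V$ is separable.

\textbf{Step 2: $X^\perp\subset V^{\perp\perp}$ for some separable $V\subset X^*$.} By Lemma \ref{split}, $Z/Z_1$ is isomorphic to a subspace of $Z$, and its dual is $D$. Hence some sequence in $D$ separates the points of $Z/Z_1$, that is, its span is weak* dense in $D$. This sequence lies in $V^{\perp\perp}$ for one separable closed $V\subset X^*$. Thus $D\subset V^{\perp\perp}$.

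For every separable closed $V_1\supset V$ in $X^*$, Lemma \ref{parts}(i) gives
\[
V_1^{\perp\perp}\subset X^*+D\subset X^*+V^{\perp\perp}.
\]
This says that $V_1^{\co}=V^{\co}$. By Lemma \ref{exact}(ii), applied to $X^*$, we get $X^{***}=X^*+V^{\perp\perp}$.

Now write $\phi\in X^\perp$ as $u+\xi$, with $u\in X^*$ and $\xi\in V^{\perp\perp}$. Restricting to $X$ gives $u=-\xi|_X$. So $\phi=\xi-\xi|_X\in D\subset V^{\perp\perp}$.

\textbf{Step 3: Conclusion.} Let $R=V^\perp\subset X^{**}$. By Step 2, every element of $X^\perp$ vanishes on $R$, so $R\subset X$. The unit ball of $R$ is weak* compact in $X^{**}$, hence weakly compact in $X$. Thus $R$ is reflexive. Its annihilator in $X^*$ is $V$, so $S^*=V$ is separable. By Lemma \ref{exact}(i), $S^{\co}\simeq Z$.

By (C1), $S^{**}$ has property (C). If $S^*$ contained $\ell_1$, then $\ell_\infty$ would be a quotient of $S^{**}$, which is impossible.
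\end{proof}

\begin{proof}[Proof of Theorem \ref{TIV}(1)]
Assume (a). By Theorem \ref{rigidity} we may take $Z=S^{\co}$, where $S^*$ is separable and does not contain $\ell_1$. Since $Z$ embeds into $\ell_\infty$, there are $c>0$ and $\phi_k\in B_{S^\perp}$ with
\[
\sup_k|\phi_k(w)|\ge c\,\dist(w,S)\qquad(w\in S^{**}).
\]
By (A5), $\phi_k$ is the weak* limit of a sequence $(u_{k,m})_m$ in $B_{S^*}$. Fix a dense sequence $(s_j)_j$ in $S$. As $\phi_k$ vanishes on $S$, we may pass to subsequences and assume that $|u_{k,m}(s_j)|\le1/(k+m)$ whenever $j\le k+m$.

Define $\Lambda:S^{**}\to\ell_\infty(\N^2)$ by $\Lambda w=(w(u_{k,m}))_{k,m}$. This operator is weak* continuous, has norm at most one, and maps $S$ into $c_0(\N^2)$. Hence
\[
c\,\dist(w,S)\le\sup_k|\phi_k(w)|\le\|\pi\Lambda w\|\le\dist(w,S).
\]
So (b) holds with $K=\Lambda(B_{S^{**}})$.

Assume (b), and let $X=X_K$ with $R_n=\R$. By Corollary \ref{bidual} and Theorem \ref{TII}, $X$ has a shrinking basis and $X^{\co}\simeq Z$. As at the end of Step 3, $X^*$ does not contain $\ell_1$. This gives (c), which trivially implies (a).
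\end{proof}

\subsection{Spaces of density less than the continuum}
We use the projectional skeletons of W. Kubi\'s \cite{Ku}. By a \emph{skeleton} on a space $W$ we mean a family $(\Pi_s)_s$ of projections of norm at most one, indexed by a directed set, such that:
\begin{enumerate}
\item[(a)] the ranges are separable and cover $W$;
\item[(b)] $\Pi_s\Pi_t=\Pi_t\Pi_s=\Pi_s$ whenever $s\le t$;
\item[(c)] every increasing sequence $(s_n)_n$ has a supremum $s$, and $\Pi_{s_n}w\to\Pi_sw$ for all $w\in W$.
\end{enumerate}
Its \emph{induced subspace} is $\Sigma=\bigcup_s\Pi_s^*(W^*)$. The set $B_\Sigma=\Sigma\cap B_{W^*}$ is convex and weak* dense in $B_{W^*}$. Each of its countable subsets lies in one of the weak* compact sets $\Pi_s^*(B_{W^*})$. We need two facts.
\begin{enumerate}
\item[(S1)] If $\Sigma=W^*$, then $W$ is WLD \cite{Ku}. By (C2), a space with a skeleton and property (C) is therefore WLD.
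\item[(S2)] If $E$ is Asplund, then $E^*$ has a skeleton in which $\ker\Pi_s=V_s^\perp$ for separable closed subspaces $V_s$ covering $E$ \cite{Ku,CF}. Its induced subspace is the union of the sets $V^{\perp\perp}$ over all separable $V\subset E$.
\end{enumerate}
The next lemma is a variant of known arguments (see \cite{Cu,Ka}).

\begin{lemma}\label{skeleton}
Let $W$ have a skeleton with induced subspace $\Sigma$, and let $E\subset W$ be a closed subspace. If $E^\perp\subset\Sigma$, or if $E$ has property (C), then both $E$ and $W/E$ have skeletons.
\end{lemma}

\begin{proof}
We first check that
\begin{equation}\label{distance}
\dist(w,E)=\sup\{\phi(w):\phi\in B_\Sigma\cap E^\perp\}\qquad(w\in W).
\end{equation}
This is clear if $E^\perp\subset\Sigma$. If $E$ has property (C), then so does $E_1=E+\R w$. The restrictions to $E_1$ of the elements of $B_\Sigma$ form a convex, weak* dense, countably closed subset of $B_{E_1^*}$. By (C2) they fill this ball, and \eqref{distance} follows from the Hahn--Banach theorem.

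The set of those $s$ with $\Pi_s(E)\subset E$ is closed under suprema of increasing sequences. We show that it is cofinal. Given $s_0$, use \eqref{distance} and separability to choose $s_0\le s_1\le\cdots$ such that the functionals in $B_\Sigma\cap E^\perp$ fixed by $\Pi^*_{s_{n+1}}$ compute $\dist(\cdot,E)$ on $\Pi_{s_n}(W)$. Let $s=\sup_ns_n$. Then the functionals $\phi\in B_\Sigma\cap E^\perp$ fixed by $\Pi_s^*$ compute this distance on $\Pi_s(W)$. For such a $\phi$ and $e\in E$ we have $\phi(\Pi_se)=\phi(e)=0$. Hence $\Pi_se\in E$.

The projections with indices in this set induce skeletons on $E$ and on $W/E$.
\end{proof}

\begin{theorem}\label{wld}
If $X$ and $X^*$ are Asplund and $Z=X^{**}/X$ has property (C), then $Z$ is WLD.
\end{theorem}

\begin{proof}
By Lemma \ref{split}, it suffices to show that $Z_0$ and $Z_1$ are WLD. Both have property (C). Let $(\Pi_s)_s$ be the skeleton on $X^{**}$ given by (S2), with induced subspace $\Sigma$.

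\textbf{Step 1: $Z_0$ is WLD.} The subspace $E=Q^{-1}(Z_1)$ satisfies $E^\perp=D\subset\Sigma$. By Lemma \ref{skeleton} and (S1), $X^{**}/E\simeq Z_0$ is WLD.

\textbf{Step 2: $Z_1^*$ is Asplund.} Let $F\subset Z_1^*$ be a separable subspace. Choose $w_k\in X^{**}$ with $\|w_k\|\le2$ and $Qw_k\in Z_1$ such that
\[
\|\eta\|=\sup_k\eta(Qw_k)\qquad(\eta\in F).
\]
Choose $s$ with $\Pi_sw_k=w_k$ for all $k$. Let $\rho:Z\to Z_1$ be the projection along $Z_0$, and for $\eta\in F$ put
\[
\xi_\eta=\eta\circ\rho\circ Q\circ\Pi_s\in\Sigma,\qquad u_\eta=\xi_\eta|_X\in X^*.
\]
By Lemma \ref{parts}(i), $\xi_\eta-u_\eta$ belongs to $D$, so it vanishes at every $w_k$. Hence
\[
w_k(u_\eta)=\xi_\eta(w_k)=\eta(Qw_k),
\]
and $\|u_\eta\|\ge\|\eta\|/2$. Thus the bounded operator $\eta\mapsto u_\eta$ embeds $F$ into the Asplund space $X^*$, and $F^*$ is separable.

\textbf{Step 3: $Z_1$ is WLD.} By Step 2 and (S2), $Z_1^{**}$ has a skeleton. Apply Lemma \ref{skeleton} to its subspace $Z_1$, and then (S1).
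\end{proof}

\begin{proof}[Proof of Theorem \ref{TIV}(2)]
WLD spaces are residua by Theorem \ref{plichko}. Conversely, let $Z=X^{\co}$ have property (C) and density less than $\mathfrak c$. If $Y\subset X$ is separable, then $Y^{**}$ has density less than $\mathfrak c$, and so does $Y^*$. Two applications of (A4) show that $Y^*$, and then $Y^{**}$, are separable. Remark \ref{biasplund} and Theorem \ref{wld} complete the proof.
\end{proof}

\section{Properties of $JL_A$}

In this last section we prove Theorem \ref{TI}. The necessity comes from Theorem \ref{rigidity} and the sufficiency from Theorem \ref{TII}. The idea of relating the descriptive complexity of a set to representations of an associated compact space by functions of the first Baire class goes back to W. Marciszewski \cite{Ma} and Pol \cite{P2}.

We view $T$ as the set of finite sequences of zeros and ones, ordered by extension $\preceq$. For $\s\in2^\N$, $\s|n$ is its initial segment of length $n$, and $1_\s$ is the indicator of the set of these segments. Write $JL=JL_{2^\N}$. For $z\in JL$ and $\s\in2^\N$, the limit
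\[
\lambda_\s(z)=\lim_nz(\s|n)
\]
exists, because it exists on the generators. The functional $\lambda_\s$ vanishes on $c_0(T)$ and on $1_\tau$ for $\tau\ne\s$, and $\lambda_\s(1_\s)=1$.

Distinct branches have finite intersection, so $JL_A/c_0(T)$ is isometric to $c_0(A)$. By (C1), $JL_A$ has property (C).

\subsection{Non-Borel sets}
We use the Arsenin--Kunugui theorem \cite[Theorem 18.18]{Ke}. It states that if $M$ and $N$ are Polish spaces and $B\subset M\times N$ is a Borel set whose sections $\{y:(x,y)\in B\}$ are all $\s$-compact, then the projection of $B$ to $M$ is Borel.

\begin{proposition}\label{necessity}
Let $Z$ be a residuum with property (C), and let $j:Z\to JL$ be a bounded injective operator. Then the set $\{\s\in2^\N:\lambda_\s\circ j\ne0\}$ is Borel.
\end{proposition}

\begin{proof}
The functionals $z\mapsto(jz)(t)$, $t\in T$, separate the points of $Z$. By Theorem \ref{rigidity} we may assume that $Z=S^{**}/S$, where $S^*$ is separable and does not contain $\ell_1$. Let $Q:S^{**}\to Z$ be the quotient map. The ball $N=B_{S^{**}}$ is weak* compact and metrizable. By (A5), every bounded linear functional on $S^{**}$ is of the first Baire class on $N$.

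For each $n$, the function $(\s,w)\mapsto(jQw)(\s|n)$ is therefore Borel on $2^\N\times N$. Passing to the limit, we see that
\[
B=\{(\s,w)\in2^\N\times N:\lambda_\s(jQw)\ne0\}
\]
is a Borel set. For fixed $\s$, the map $\lambda_\s\circ j\circ Q$ is itself a bounded linear functional on $S^{**}$, so it is of the first Baire class on $N$. Hence the section of $B$ at $\s$ is $F_\s$ in $N$, and thus $\s$-compact. The set in the statement is the projection of $B$, so it is Borel.
\end{proof}

\subsection{Borel sets}

\begin{proposition}\label{sufficiency}
If $A$ is Borel, then $JL_A$ is isometric to $Z_K$ for a sequence $\cR$ of finite-dimensional spaces and a convex, symmetric, weak* compact set $K\subset\ell_\infty(\cR)$.
\end{proposition}

\begin{proof}
\textbf{Step 1: The set $K$.} There are a closed set $F\subset\N^\N$ and a continuous bijection $g:F\to A$ \cite[Theorem 13.7]{Ke}. Let $\mathcal S$ be the tree of finite initial segments of the elements of $F$, and let $\Omega=\mathcal S\cup F$. We identify each $p\in\Omega$ with the set of its finite initial segments. Since $F$ is closed, $\Omega$ becomes the set of all downward closed chains of $\mathcal S$ that contain the root. This is a compact subset of $\{0,1\}^{\mathcal S}$.

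For $p\in\Omega$, let $p^{(n)}$ be the longest initial segment of $p$ whose length and entries are all at most $n$. The map $p\mapsto p^{(n)}$ is locally constant, and $p^{(n)}$ increases to $p$ as $n\to\infty$.

For $s\in\mathcal S$, let $\theta(s)$ be the longest $t\in T$ such that $|t|\le|s|$ and $t\preceq g(b)$ for every $b\in F$ extending $s$. The map $\theta$ is monotone. Since $g$ is continuous, $\theta(b^{(n)})$ increases to $g(b)$ for every $b\in F$.

Let $R_n$ be the subspace of $c_0(T)$ of the functions supported on $T_n=\{t:|t|\le n\}$. For $u\in c_0(T)$ and $p\in\Omega$, define $\hat u$ and $x_p$ in $\ell_\infty(\cR)$ by
\[
\hat u(n)=u\,1_{T_n},\qquad x_p(n)=1_{\{t\,:\,t\preceq\theta(p^{(n)})\}}.
\]
The map $p\mapsto x_p$ is weak* continuous. For a finite signed Borel measure $\mu$ on $\Omega$, let $x_\mu=\int x_p\,d\mu(p)$, the integral being taken coordinatewise. Set
\[
K=\{\hat u+x_\mu:u\in B_{\ell_1(T)},\ \|\mu\|\le1\}.
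\]
This set is convex and symmetric. It is weak* compact, being a continuous image of a product of two weak* compact balls.

\textbf{Step 2: The isometry.} Let $u\in c_{00}(T)$, let $b_1,\dots,b_k\in F$ be distinct, and let $a_1,\dots,a_k\in\R$. Put
\[
z=u+\sum_{i=1}^ka_i1_{g(b_i)},\qquad y=\hat u+\sum_{i=1}^ka_ix_{b_i}.
\]
Choose $m$ such that $u$ is supported on $T_m$ and the branches $g(b_i)$ are pairwise disjoint outside $T_m$. For large $n$, all the nodes $\theta(b_i^{(n)})$ have length greater than $m$, and then
\[
\|y(n)\|_\infty=\max\Big\{\|z\,1_{T_m}\|_\infty,\ \max_i|a_i|\Big\}=\|z\|_\infty.
\]
Hence $z\mapsto\pi y$ extends to an isometric embedding $J:JL_A\to Z_K$. By continuity, $Ju=\pi\hat u$ for every $u\in c_0(T)$.

\textbf{Step 3: $J$ is onto.} It remains to show that every $\pi x_\mu$ is in the range of $J$. If $p\in F$, then $\pi x_p=J1_{g(p)}$. If $p\in\mathcal S$, then $p^{(n)}=p$ for large $n$, so $\pi x_p=J1_{\{t\,:\,t\preceq\theta(p)\}}$. As the range of $J$ is closed, this settles the purely atomic measures.

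We may now assume that $\mu$ is positive and has no atoms. Since $\mathcal S$ is countable, $\mu$ is concentrated on $F$. Since $g$ is injective, the image of $\mu$ under $g$ is a measure on $2^\N$ without atoms. Therefore
\[
u(t)=\mu\{b\in F:t\preceq g(b)\}
\]
defines an element of $c_0(T)$. For each $t\in T$, the numbers
\[
x_\mu(n)(t)=\mu\{b\in F:t\preceq\theta(b^{(n)})\}
\]
increase to $u(t)$. Because $0\le x_\mu(n)\le u$ and $u\in c_0(T)$, the convergence is uniform in $t$. Thus $\pi x_\mu=\pi\hat u=Ju$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TI}]
If $A$ is Borel, then $JL_A$ is isometric to $X_K^{**}/X_K$, by Proposition \ref{sufficiency} and Theorem \ref{TII}. Conversely, suppose that $JL_A$ is a residuum, and apply Proposition \ref{necessity} to its inclusion into $JL$. The functional $\lambda_\s$ is non-zero on $JL_A$ exactly when $\s\in A$, so $A$ is Borel.
\end{proof}

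\begin{corollary}
There is a closed subalgebra of $\ell_\infty$ of density $\aleph_1$ which is not isomorphic to $X^{**}/X$ for any Banach space $X$. Moreover, being a residuum is not a three-space property.
\end{corollary}

\begin{proof}
There is a non-Borel set $A\subset2^\N$ of cardinality $\aleph_1$. Indeed, if $\aleph_1<\mathfrak c$ then every set of this cardinality will do, and otherwise every non-Borel set will do. The space $JL_A$ is a closed subalgebra of $\ell_\infty(T)$ of density $\aleph_1$, and it is not a residuum. Its subspace $c_0(T)$ and the corresponding quotient $c_0(A)$ are residua.
\end{proof}

\begin{remark}
For an explicit counterexample, identify $2^\N$ with the power set of $\mathbb Q$ and let $A$ be the family of well-ordered subsets of $\mathbb Q$, which is not Borel \cite{Ke}. Proposition \ref{necessity} also applies to the closed subspace of $JT^*$ generated by $JT_*$ and the branch functionals indexed by a non-Borel set. So this subspace is not a residuum, and the same holds for the corresponding subspace of the bidual $X_\alpha^{**}$ studied in \cite{AM}.
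\end{remark}

By \eqref{duality} and Theorem \ref{TIII}, the dual of every Plichko space is a residuum. We do not know the answer to the following.

\begin{question}
Is every dual Banach space isomorphic to $X^{**}/X$ for some Banach space $X$?
\end{question}

\end{document}
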